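\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title[Bound States in Spite of Drift]{Bound States in Spite of Drift:\\ Crossed Fields and the Iwatsuka Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider eigenvalue problems for the magnetic Schr\"odinger operators
\[
-\partial_x^2+(-i\partial_y-A(x))^2+W(x)+V(x,y),\quad (x,y)\in\R^2,\quad A'=B.
\]
Two conjectures assert that the drift in the $y$-direction destroys all eigenvalues. We disprove both and prove sharp substitutes. For crossed fields, where $B$ is constant and $W=Ex$, a bounded compactly supported potential $V$ produces no eigenvalue if its width in the drift direction is less than $\pi E/B^2$. For every larger width and all $B,E>0$ we construct a real $V\in C_{\mathrm c}^\infty$ with an embedded eigenvalue. For the Iwatsuka model, where $V=W=0$ and $B$ is positive, the $n$-th band is flat if and only if $B$ comes from an explicit Toda chain with $n$ degrees of freedom. This gives nonconstant periodic fields with an eigenvalue, and purely absolutely continuous spectrum for all fields outside a countable union of finite-dimensional families.
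\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}

The subject of this paper is the point spectrum of the operator $H=H_0+V$ in $L^2(\R^2)$, where
\begin{equation}\label{eq:H0}
H_0=-\partial_x^2+(-i\partial_y-A(x))^2+W(x),\qquad A(x)=\int_0^xB(s)\,ds.
\end{equation}
The magnetic field $B$ and the electric potential $W$ depend only on $x$, while the real potential $V(x,y)$ models an impurity. If $B>0$ is constant and $W=V=0$, the spectrum consists of the Landau levels $(2n+1)B$. If $B$ or $W$ varies, a classical particle typically drifts in the $y$-direction, and one expects the eigenvalues to disappear. This expectation has been formulated in two settings.

The first is that of \emph{crossed fields}, where $B>0$ is constant and $W=Ex$ with $E>0$. The conjecture is that $H$ has no eigenvalues for decaying real potentials $V$, see \cite{DP,DKP}. Dimassi and Petkov \cite{DP} proved that there are at most finitely many. Dimassi, Kawamoto and Petkov \cite{DKP} proved the conjecture for potentials whose support is sufficiently narrow in the drift direction. Resonances that arise from impurity states in a weak electric field were studied in \cite{GM,FK}.

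The second is the \emph{Iwatsuka model}, where $V=W=0$ and $B$ lies between two positive constants. The conjecture, which goes back to \cite{Iw} and \cite[Section 6.5]{CFKS}, is that the spectrum is purely absolutely continuous unless $B$ is constant. Iwatsuka \cite{Iw} proved this under conditions at infinity, for instance when $B$ has different limits at $\pm\infty$. Further sufficient conditions, also for local variations of a constant field, are given in \cite{MP,EK,Tu}.

To our knowledge both conjectures have remained open. We show that they are false, and we locate the failure. For crossed fields and compactly supported $V$, the critical width of the support is the distance
\begin{equation}\label{eq:L}
L=\frac{\pi E}{B^2}
\end{equation}
by which the particle drifts during one cyclotron period. For the Iwatsuka model we determine all exceptional fields.

Part of our argument resembles the method by which Beyn and Otten \cite{BO} prove that localized rotating waves decay exponentially. They split the operator into a far-field part, a small part and a compactly supported part, and treat the last one as a source. They then construct a solution by contraction in an exponentially weighted space, and identify it with the given solution by uniqueness in a larger space. Our decay estimate has similar existence and uniqueness steps for the fibers of \eqref{eq:H0}, uniformly for wave numbers in a complex half-plane. The uniformity turns the decay estimate into a rigidity statement. Like them, we represent the far-field solution as a time integral of a flow with a rotational drift. In the symmetric gauge and for constant $B$, the operator $-iH_0$ is an Ornstein--Uhlenbeck operator with skew-symmetric drift, diffusion coefficient $i$ and a potential term. We stop the integral after one full rotation.

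Several ideas are borrowed. Complex wave numbers were used to exclude flat bands by Thomas \cite{Th}, and entire Fourier transforms to exclude embedded eigenvalues in \cite{KV}, among others. Defining the potential from the wave function goes back to von Neumann and Wigner \cite{vNW}. Our compactly supported correction of the current is modeled on the gluing method of Corvino \cite{Co}. Chains of Laplace transformations, their relation to the Toda lattice, and their use in constructing magnetic operators with infinitely degenerate levels are found in Novikov and Veselov \cite{NV}. The link between Toda chains and rational functions with positive residues is due to Moser \cite{Mo}. What we add to these two works is that every flat band comes from such a chain, and that the chain can be closed with $W=0$ and a positive nonconstant field.

\section{Assumptions and main results}\label{sec:2}

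\subsection{Assumptions and main results}

\begin{assumption}
For measurable $B,W:\R\to\R$ consider the conditions
\begin{align}
&|B(x)|+|W(x)|\leqslant C(1+|x|)\ \text{ for some } C>0,\tag{A1}\label{A1}\\
&\liminf_{|x|\to\infty}A(x)/x>0,\tag{A2}\label{A2}\\
&B\geqslant 0.\tag{A3}\label{A3}
\end{align}
\end{assumption}

All three hold in both settings of Section \ref{sec:1}. The \textbf{growth condition} \eqref{A1} and the \textbf{confinement condition} \eqref{A2} are used throughout, whereas the \textbf{sign condition} \eqref{A3} enters only in the classification of flat bands.

The Fourier transform in $y$ turns $H_0$ into the direct integral of
\[
h(k)=-\partial_x^2+(A(x)-k)^2+W(x),\quad k\in\R.
\]
By \eqref{A1} and \eqref{A2} this is an analytic family of self-adjoint operators with compact resolvent. Its eigenvalues $e_0(k)<e_1(k)<\dots$, the \textbf{band functions}, are simple and real analytic. Hence $H_0$ has no singular continuous spectrum, and $\lambda$ is an eigenvalue of $H_0$ if and only if $e_n\equiv\lambda$ for some $n$, see \cite[Section XIII.16]{RS}. Such a band is called \textbf{flat}.

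\begin{theorem}[Crossed fields]\label{thm:crossed}
Let $B,E>0$ be constants, let $W=Ex$, and let $L$ be given by \eqref{eq:L}.

\textbf{(1)} If $V\in L^\infty(\R^2,\R)$ has compact support contained in an open strip $\R\times(y_0,y_0+L)$, then $H_0+V$ has no eigenvalues.

\textbf{(2)} For every $\lambda\in\R$ there is $x_\star\in\R$ with the following property. For every $\delta>0$ there exists $V\in C^\infty_{\mathrm c}(\R^2,\R)$, supported within distance $\delta$ of the two points $(x_\star,0)$ and $(x_\star,L)$, such that $\lambda$ is an eigenvalue of $H_0+V$.
\end{theorem}

Part (1) does not restrict the size of $V$. Part (2) disproves the first conjecture for all field strengths and shows that the constant $L$ is optimal. We do not decide the case of a support of width exactly $L$.

\begin{theorem}[Flat bands]\label{thm:flat}
Let \eqref{A1}--\eqref{A3} be satisfied, and let $n\in\N_0$, $\lambda\in\R$. Then $e_n\equiv\lambda$ if and only if there are locally Lipschitz real functions $a_0=0$, $a_1,\dots,a_n>0$ and $b_0,\dots,b_n$ on $\R$ such that, almost everywhere,
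\begin{gather}
a_j'=2a_j(b_j-b_{j-1}),\qquad b_{j-1}'=a_j-a_{j-1},\qquad j=1,\dots,n,\label{eq:toda}\\
b_n=A,\qquad 2a_n=\lambda-B-W.\label{eq:closure}
\end{gather}
\end{theorem}

\begin{corollary}[Iwatsuka model]\label{cor:iw}
Let $W=0$.

\textbf{(1)} For every $n\geqslant1$ and $\bar B>0$ there is a $2n$-parameter family of nonconstant real analytic fields, with $\|B-\bar B\|_\infty$ as small as desired, for which $e_n\equiv(2n+1)\bar B$. For $n=1$ these fields are periodic.

\textbf{(2)} If \eqref{A1}, \eqref{A2} hold and $H_0$ has an eigenvalue, then $B$ agrees almost everywhere with a real analytic function.

\textbf{(3)} If \eqref{A1}--\eqref{A3} hold and $e_n\equiv\lambda$, then $B$ and $A(x)-\lambda x/(2n+1)$ are bounded. If in addition $B$ has a limit at $+\infty$ or at $-\infty$, then $B$ is constant.
\end{corollary}

Part (1) disproves the second conjecture. Parts (2) and (3) confirm it for every bounded compactly supported variation of a constant positive field, regardless of sign, and for every field of the Iwatsuka model that has a limit at one end.

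\subsection{Outline of proof}

In Section \ref{sec:3} we show that solutions of $h(k)\varphi=\lambda\varphi$ which are square integrable at $+\infty$ are governed by the weight $\exp(-\int(A-k))$, uniformly in left half-planes of $k$.

Section \ref{sec:4} treats crossed fields. An eigenfunction $u$ requires that the source $-Vu$ radiate into none of the bands. The relevant wave numbers form an arithmetic progression of step $2\pi/L$. For a narrow source, Carlson's theorem then forces $u$ to vanish on a half-plane. In contrast, two copies of a source at distance $L$ can cancel in all bands at once. This produces a complex potential, which we make real by tuning the energy and correcting the current.

In Section \ref{sec:5} we apply the estimate at both ends of the line. For a flat band the two half-planes cover $\C$, and Liouville's theorem shows that the eigenfunction is the weight times a polynomial in $k$. Lowering the degree step by step gives \eqref{eq:toda}. Section \ref{sec:6} analyzes the chain for $W=0$ and ends with an example that can be checked by hand.

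\section{Exponential decay for complex wave numbers}\label{sec:3}

We fix $\lambda\in\R$, write $p=A-k$ and $q=B+W-\lambda$, and denote derivatives in $x$ by a prime. Where $\varphi\neq0$, the equation $h(k)\varphi=\lambda\varphi$ is equivalent to
\begin{equation}\label{eq:riccati}
m'=2pm+q-m^2,\qquad m=\varphi'/\varphi+p.
\end{equation}

\begin{lemma}\label{lem:decay}
Let \eqref{A1}, \eqref{A2} be satisfied and let $K\in\R$. For $\Re k<K$ there is a nontrivial solution $\varphi(\cdot,k)$ of $h(k)\varphi=\lambda\varphi$, with $\varphi$ and $\varphi'$ holomorphic in $k$, which has the following properties.

\textbf{(1)} For some $c>0$ we have $\varphi,\varphi'=O(e^{-cx^2})$ as $x\to+\infty$. Every solution in $L^2(0,\infty)$ is a multiple of $\varphi$.

\textbf{(2)} On each compact interval, $\varphi$ has no zeros for large $|k|$, and $m_+:=\varphi'/\varphi+p$ tends to zero uniformly as $|k|\to\infty$, $\Re k<K$.
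\end{lemma}

\begin{proof}
We construct the solution in the far field, prove uniqueness, and then let $|k|\to\infty$.

1. Existence in the weighted class: Choose $\beta,C_1>0$ and $R\geqslant1$ such that $2(A(x)-K)\geqslant\beta x$ and $|q(x)|\leqslant C_1\beta x$ for $x\geqslant R$. Enlarge $R$ so that $\beta R\geqslant8C_1$. On $C_{\mathrm b}([R,\infty))$ define
\[
(\mathcal Fm)(x)=-\int_x^\infty e^{-2\int_x^sp}\,\big(q(s)-m(s)^2\big)\,ds.
\]
The exponential is bounded by $e^{-\beta(s^2-x^2)/2}$, so $\|\mathcal Fm\|_\infty\leqslant C_1+\|m\|_\infty^2/(\beta R)$. Thus $\mathcal F$ maps the ball of radius $2C_1$ into itself, with Lipschitz constant at most $4C_1/(\beta R)\leqslant\frac12$. Its fixed point $m$ is holomorphic in $k$ and solves \eqref{eq:riccati}. We put $\varphi=\exp\int_R^x(m-p)$ and continue $\varphi$ to $\R$ as a solution of the linear equation. The decay in (1) follows.

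2. Uniqueness in $L^2$: Choose $x_1$ such that $\Re p^2+W-\lambda\geqslant0$ on $[x_1,\infty)$. Then $|\psi|^2$ is convex there for every solution $\psi$. If there were two independent solutions in $L^2(0,\infty)$, a nontrivial combination would vanish at $x_1$. By convexity it would be unbounded and increasing in modulus, a contradiction.

3. The limit in the far field: For fixed $x\geqslant R$, the quantity $(\mathcal F0)(x)$ is the Laplace transform of an $L^1$-function, evaluated at $2(K-k)$. It tends to zero as $|k|\to\infty$ by the Riemann--Lebesgue lemma. Along any sequence $|k|\to\infty$ let $\ell(x)=\limsup|m(x,k)|\leqslant 2C_1$. Fatou's lemma gives $\sup\ell\leqslant(\sup\ell)^2/(\beta R)\leqslant\frac14\sup\ell$. Hence $\ell=0$.

4. The limit on compact intervals: Let $I=[x_0,x_1]$ with $x_1\geqslant R$. As long as $\varphi\neq0$ on $[x,x_1]$, we have
\[
m_+(x)=r_k(x)+\int_x^{x_1}e^{-2\int_x^sp}m_+^2\,ds,\qquad
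r_k(x)=e^{-2\int_x^{x_1}p}m(x_1)-\int_x^{x_1}e^{-2\int_x^sp}q\,ds.
\]
The exponentials are bounded uniformly for $\Re k<K$. Moreover, $r_k\to0$ uniformly on $I$. For the first term this is step 3. For the second, approximate $q(s)e^{-2\int_0^sA}$ in $L^1(I)$ by step functions. For large $|k|$, a continuity argument starting at $x_1$ gives $|m_+|\leqslant2\|r_k\|_\infty$. In particular $\varphi$ cannot reach a zero in $I$, and (2) follows.
\end{proof}

By (1), the function $m_+(x,\cdot)$ does not depend on $K$ and is meromorphic on $\C$. The reflection $(x,k)\mapsto(-x,-k)$ gives the same statements for solutions in $L^2(-\infty,0)$. The corresponding function $m_-=\varphi'/\varphi+p$ tends to zero as $|k|\to\infty$ in right half-planes.

\section{Eigenvalues in crossed fields}\label{sec:4}

Rescaling lengths by $\sqrt B$ replaces $(B,E)$ by $(1,EB^{-3/2})$. We therefore assume $B=1$ and $L=\pi E$. Then
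\begin{equation}\label{eq:osc}
h(k)=-\partial_x^2+\Big(x-k+\frac E2\Big)^2+Ek-\frac{E^2}4,\qquad e_n(k)=2n+1+Ek-\frac{E^2}4.
\end{equation}

\subsection{Narrow potentials}

\begin{proof}[Proof (of Theorem \ref{thm:crossed}(1))]
Let $(H_0+V)u=\lambda u$ with $u\in L^2$, and put $f=-Vu$. After a translation in $y$, the support of $f$ lies in $[x_0,x_1]\times[-\ell,\ell]$ with $\ell<L/2$. Its Fourier transform $\hat f(x,k)$ in $y$ is entire in $k$ and satisfies $\|\hat f(\cdot,k)\|_{L^2}\leqslant Ce^{\ell|\Im k|}$. The equation $e_n(k)=\lambda$ has the single solution $k_n=k_0-2n/E$. For $K>k_0$ take $\varphi$ from Lemma \ref{lem:decay} and set
\[
F(k)=\int_{x_0}^{x_1}\hat f(x,k)\varphi(x,k)\,dx,\quad\Re k<K.
\]

1. Zeros of $F$: Let $\phi_n(k)$ be the normalized Hermite eigenfunction of $h(k)$. For almost every real $k$,
\[
E(k-k_n)\langle\phi_n(k),\hat u(\cdot,k)\rangle=\langle\phi_n(k),\hat f(\cdot,k)\rangle.
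\]
The scalar product on the left is square integrable in $k$, and the right-hand side is continuous. Hence the latter vanishes at $k_n$. Since $\varphi(\cdot,k_n)$ is a multiple of $\phi_n(k_n)$, we obtain $F(k_n)=0$ for all $n$.

2. Vanishing of $F$: For $N$ large and $\Re k\leqslant k_N$, Lemma \ref{lem:decay}(2) shows that $\varphi(x_0,k)\neq0$ and that
\[
\frac{\varphi(x,k)}{\varphi(x_0,k)}=\exp\int_{x_0}^x\big(k-s+m_+(s,k)\big)\,ds
\]
is bounded uniformly in $k$ and $x\in[x_0,x_1]$. Put $k=k_N-2\zeta/E$ and $G(\zeta)=F(k)/\varphi(x_0,k)$. Then $G$ is holomorphic for $\Re\zeta\geqslant0$, vanishes on $\N_0$, and satisfies $|G(\zeta)|\leqslant Ce^{c|\Im\zeta|}$ with $c=2\ell/E<\pi$. By Carlson's theorem \cite[Section 9.2]{Bo}, every such function is zero. Thus $F=0$ on $\Re k<K$.

3. Vanishing of $u$: For almost every real $k<K$, the function $\hat u(\cdot,k)$ lies in $L^2(\R)$ and solves $(h(k)-\lambda)\hat u=\hat f$. It is a multiple of $\varphi$ for $x>x_1$. Since $(\hat u\varphi'-\hat u'\varphi)'=\hat f\varphi$ and $F(k)=0$, it is also a multiple of $\varphi$ for $x<x_0$. But $\varphi\notin L^2(-\infty,0)$ unless $k$ is one of the $k_n$. As $K$ is arbitrary, $u=0$ for $x<x_0$. Finally, $u\in H^2_{\mathrm{loc}}$ satisfies $|\Delta u|\leqslant C(|u|+|\nabla u|)$ on each bounded set. Such a function vanishes identically if it vanishes on an open set \cite[Theorem 17.2.6]{Ho}.
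\end{proof}

\subsection{Sources that do not radiate}

We write $z=(x,y)$ and $D_r=\{|z|<r\}$. For $g\in C_{\mathrm c}^\infty(\R^2)$ and $\lambda\in\R$ define
\[
\mathcal R_\lambda g=i\int_0^\pi e^{-it(H_0-\lambda)}g\,dt\in L^2(\R^2).
\]
By \eqref{eq:osc}, $e^{-i\pi h(k)}$ is the scalar $-e^{i\pi E^2/4}e^{-ikL}$. Consequently,
\begin{equation}\label{eq:pair}
(H_0-\lambda)\mathcal R_\lambda g=g(x,y)+\gamma\,g(x,y-L),\qquad\gamma=e^{i\pi(\lambda+E^2/4)}.
\end{equation}
Thus $u=\mathcal R_\lambda g$ is smooth and square integrable, and it solves the free equation outside a compact set. We would like to take $V=-(H_0-\lambda)u/u$. The \textbf{current} $j(u)=\Im\big(\bar u\,(\partial_xu,\partial_yu-ixu)\big)$ satisfies
\begin{equation}\label{eq:current}
\dv j(u)=-\Im\big(\bar u\,(H_0-\lambda)u\big),
\end{equation}
so $V$ is real exactly when the current is divergence free. We first arrange that each source emits zero total current.

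Interior elliptic estimates give $\|w\|_{H^{2n}(D_r)}\leqslant C\|(H_0+i)^nw\|$. By duality we obtain, for $n=1,2$, fixed $\chi\in C_{\mathrm c}^\infty(\R^2)$ and all $g\in C^\infty_{\mathrm c}(D_{1/4})$,
\begin{equation}\label{eq:dual}
\|\chi\mathcal R_\lambda g\|_{H^{-2n}}\leqslant C\|(H_0-i)^{-n}g\|\leqslant C'\|g\|_{H^{-2n}},
\end{equation}
uniformly in $\lambda\in\R$.

In polar coordinates let $u_\star=U(r)e^{2i\theta}$, where $U$ is smooth and positive on $(0,\infty)$, $U=r^2$ for $r\leqslant1$, and $U=r^{-2}$ for $r\geqslant2$. Then $u_\star\in L^2(\R^2)$, and $g_\star=-\Delta u_\star$ is supported in $1\leqslant r\leqslant2$. For small $\eps>0$ put
\[
g_\eps(z)=\eps^{-4}g_\star(z/\eps),\qquad\Phi_\eps(\lambda)=\int_{\partial D_{L/2}}j(\mathcal R_\lambda g_\eps)\cdot\mathbf n,
\]
where $\mathbf n$ is the outer normal. The moments of $g_\star$ of order $0$ and $1$ vanish, while Green's formula gives $\int g_\star r^2e^{-2i\theta}\,dz=8\pi$. Hence $g_\eps$ converges in $H^{-4}$ to a nonzero distribution $g_0$.

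\begin{lemma}[Vanishing flux]\label{lem:flux}
There are $\lambda_\star\in\R$ and, for small $\eps$, real numbers $\lambda_\eps\to\lambda_\star$ with $\Phi_\eps(\lambda_\eps)=0$.
\end{lemma}

\begin{proof}
We show that $\Phi_\eps$ has a limit which changes sign.

1. The limit: Let $\nu_\eps$ be the spectral measure of $H_0$ for the vector $g_\eps$. By \eqref{eq:pair} and \eqref{eq:current},
\begin{equation}\label{eq:sinc}
\Phi_\eps(\lambda)=\Im\int\overline{g_\eps}\,\mathcal R_\lambda g_\eps\,dz=\int_\R\frac{\sin\pi(s-\lambda)}{s-\lambda}\,d\nu_\eps(s).
\end{equation}
By \eqref{eq:dual}, $\mathcal R_\lambda g_\eps$ converges in $H^{-4}_{\mathrm{loc}}$, uniformly in $\lambda$. It solves $H_0u=\lambda u$ near $\partial D_{L/2}$, where interior estimates hold with constants polynomial in $\lambda$. So $\Phi_\eps$ converges locally uniformly, and under a common polynomial bound, to a function $\Phi_0$. By \eqref{eq:sinc} the Fourier transform of $\Phi_0$ is supported in $[-\pi,\pi]$. In particular, $\Phi_0$ is real analytic.

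Also by \eqref{eq:dual}, $(H_0-i)^{-2}g_\eps$ converges in $L^2$. The limit is nonzero because $g_0\neq0$. Let $\nu_0$ be its spectral measure multiplied by $(1+s^2)^2$. Then \eqref{eq:sinc} yields
\begin{equation}\label{eq:test}
\int\eta\,\Phi_0\,d\lambda=\pi\int\eta\,d\nu_0
\end{equation}
for all Schwartz functions $\eta$ with $\operatorname{supp}\hat\eta\subset[-\pi,\pi]$.

2. Decay of $\nu_0$ at $-\infty$: By Mehler's formula, the kernel of $e^{-h(k)}$ on the diagonal equals
\[
(2\pi\sinh2)^{-1/2}\exp\Big(-\Big(x-k+\frac E2\Big)^2\tanh1-Ek+\frac{E^2}4\Big).
\]
This is bounded for $|x|\leqslant1$ and $k\in\R$. Hence the Hilbert--Schmidt norm of $1_{\{|x|\leqslant1\}}e^{-h(k)/2}$ is bounded in $k$, and $\|w\|_{L^2(D_1)}\leqslant C\|e^{H_0/2}w\|$. If $w$ lies in the spectral subspace for $[-s-1,-s]$, $s\geqslant1$, it follows that
\[
|\langle w,g_\eps\rangle|\leqslant C\|w\|_{H^4(D_{1/2})}\leqslant C\sum_{n=0}^2\|H_0^nw\|_{L^2(D_1)}\leqslant Cs^2e^{-s/2}\|w\|.
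\]
Therefore $\nu_0([-s-1,-s])\leqslant Cs^4e^{-s}$.

3. Change of sign: Fix a Schwartz function $\eta_0>0$ with $\operatorname{supp}\hat\eta_0\subset[-1,1]$. By \eqref{eq:test}, $\Phi_0$ is positive somewhere. Suppose that $\Phi_0\geqslant0$ on $\R$. For large $n\in\N$ insert
\[
\eta(s)=\eta_0(s+6n)\left(\frac{\sin((s+6n)/n)}{(s+6n)/n}\right)^{2n}
\]
into \eqref{eq:test}. This is allowed since $\operatorname{supp}\hat\eta\subset[-3,3]$. We have $\eta\geqslant c>0$ for $|s+6n|\leqslant3$, and $\eta\leqslant9^{-n}\eta_0(s+6n)$ for $s\geqslant-3n$. Using step 2 for $s\leqslant-3n$, we find
\[
\int_{-6n-3}^{-6n+3}\Phi_0\,d\lambda\leqslant Cn^4\big(9^{-n}+e^{-3n}\big)\leqslant Ce^{-2n}.
\]
Thus $t\mapsto\int e^{-it\lambda}\eta_0\Phi_0\,d\lambda$ is continuous for $-\frac14\leqslant\Im t\leqslant0$ and holomorphic in the interior. It vanishes for real $t>\pi+1$, hence identically. This gives $\Phi_0=0$, a contradiction.

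So the analytic function $\Phi_0$ changes sign at an isolated zero $\lambda_\star$. The intermediate value theorem provides $\lambda_\eps$.
\end{proof}

\subsection{Correction of the current}

The next lemma removes a small divergence of mean zero without changing the current outside an annulus. We state it on the flat cylinder $\R\times\T$, $\T=\R/2\pi\mathbb Z$, with coordinates $(t,\theta)$.

\begin{lemma}\label{lem:glue}
Let $\Sigma=[t_0,t_1]\times\T$, let $\varrho_0=\varrho_0(t)$ be smooth and positive, and let $v_0=(0,2)$. There is $\delta_0>0$ with the following property. Let $\varrho$ and $v$ be a smooth real function and a smooth real vector field on $\Sigma$ with $\|(\varrho-\varrho_0,v-v_0)\|_{C^3}\leqslant\delta_0$. Suppose that $f=\dv(\varrho v)$ vanishes near $\partial\Sigma$ and has integral zero. Then there are real $\mu,S\in C^\infty(\R\times\T)$, with $\mu$ and $\nabla S$ supported in $\Sigma$, such that
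\[
\varrho+\mu>0,\qquad\dv\big((\varrho+\mu)(v+\nabla S)\big)=0\quad\text{on }\Sigma.
\]
\end{lemma}

\begin{proof}
Let $X$ be the space of real smooth functions on $\R\times\T$ with support in $\Sigma$ and integral zero. We may assume that $\varrho_0$ is defined on $\R$ and constant for large $|t|$.

1. The linearized equation: For $\omega\in X$ we solve
\begin{equation}\label{eq:lin}
\dv(\varrho_0\nabla S)+2\partial_\theta\mu=\omega.
\end{equation}
Split $\omega=\omega_0(t)+\omega_\perp$, where $\omega_0$ is the mean over $\theta$, and define $S_0(t)$ by $\varrho_0\partial_tS_0=\int_{-\infty}^t\omega_0$. Then $\partial_tS_0$ is supported in $[t_0,t_1]$.

Choose smooth functions $\xi_\pm,\chi_\pm$ of $t$, constant for large $|t|$, with $\xi_++\xi_-=1$, $\chi_\pm\xi_\pm=\xi_\pm$, $\chi_+=0$ for $t\leqslant t_0$, and $\chi_-=0$ for $t\geqslant t_1$. On functions with zero mean over $\theta$ let $\Lambda=|\partial_\theta|\geqslant1$, and put
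\[
\sigma_\pm=(\partial_t\mp\Lambda)^{-2}(\xi_\pm\omega_\perp/\varrho_0),\qquad S=S_0+\chi_+\sigma_++\chi_-\sigma_-.
\]
Since $(\partial_t-\Lambda)^{-1}w=-\int_t^\infty e^{-(s-t)\Lambda}w(s)\,ds$, we have $\sigma_+=0$ for $t\geqslant t_1$. Likewise $\sigma_-=0$ for $t\leqslant t_0$. So $\nabla S$ is supported in $\Sigma$. The identity $\Delta=(\partial_t\mp\Lambda)^2\pm2\Lambda(\partial_t\mp\Lambda)$ gives
\[
\dv(\varrho_0\nabla S)-\omega=\sum_\pm\Big(\pm2\varrho_0\chi_\pm\Lambda(\partial_t\mp\Lambda)\sigma_\pm+\alpha_\pm\partial_t\sigma_\pm+\beta_\pm\sigma_\pm\Big)
\]
with $\alpha_\pm,\beta_\pm\in C_{\mathrm c}^\infty(\R)$ depending only on $t$. This function is supported in $\Sigma$ and has zero mean over $\theta$. Applying $-\frac12\partial_\theta^{-1}$ to it defines $\mu$, and \eqref{eq:lin} holds.

Write $\mathcal T\omega=(\mu,\nabla S)$. Apart from the explicit term $\partial_tS_0$, the operator $\mathcal T$ is a finite sum of Fourier multipliers that map $L^2$ to $H^1$, composed on both sides with smooth functions of $t$. Here we use that $\partial_\theta^{-1}\Lambda$ is bounded. Therefore $\|\mathcal T\omega\|_{H^{n+1}}\leqslant C_n\|\omega\|_{H^n}$, and Leibniz' rule gives
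\begin{equation}\label{eq:tame}
\|\partial^\alpha\mathcal T\omega\|_{H^1}\leqslant C\|\partial^\alpha\omega\|_{L^2}+C_n\|\omega\|_{H^{n-1}},\quad|\alpha|=n\geqslant1,
\end{equation}
with $C$ independent of $n$.

2. The nonlinear equation: For $(\mu,\nabla S)=\mathcal T\omega$ the required equation reads $\omega=-f-\mathcal N(\omega)$, where
\[
\mathcal N(\omega)=\dv\big((\varrho-\varrho_0)\nabla S+\mu(v-v_0)+\mu\nabla S\big)\in X.
\]
We have $\|f\|_{H^2}\leqslant C\delta_0$, and $H^3$ is an algebra. For small $\delta_0$, the iteration $\omega^{(0)}=0$, $\omega^{(i+1)}=-f-\mathcal N(\omega^{(i)})$ therefore stays in an $H^2$-ball of radius $C\delta_0$ and contracts there. Its limit solves the equation, and $\varrho+\mu>0$.

3. Smoothness: Let $|\alpha|=n\geqslant3$. In $\partial^\alpha\mathcal N(\omega^{(i)})$, the terms with $n+1$ derivatives on $\mathcal T\omega^{(i)}$ are bounded in $L^2$ by $C\delta_0\|\partial^\alpha\mathcal T\omega^{(i)}\|_{H^1}$, with $C$ independent of $n$. By Sobolev embedding the other terms are bounded by $C_n(1+\|\mathcal T\omega^{(i)}\|_{H^n})^2$, where $C_n$ may depend on $\varrho$ and $v$. By \eqref{eq:tame} we can choose $\delta_0$, independently of $n$, so that
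\[
\|\partial^\alpha\omega^{(i+1)}\|_{L^2}\leqslant\tfrac12\|\partial^\alpha\omega^{(i)}\|_{L^2}+C_n\big(1+\|\omega^{(i)}\|_{H^{n-1}}\big)^2.
\]
By induction on $n$ the iterates are bounded in every $H^n$. Hence the limit is smooth.
\end{proof}

\subsection{Construction of the potential}

\begin{proof}[Proof (of Theorem \ref{thm:crossed}(2))]
Let $u_\eps=\mathcal R_{\lambda_\eps}g_\eps$ with $\lambda_\eps$ from Lemma \ref{lem:flux}. We identify $u_\eps$ near the two sources (step 1), correct it there (step 2), and shift the energy (step 3).

1. We have $\|g_\eps\|_{H^{-2}}\leqslant\|\eps^{-2}u_\star(\cdot/\eps)\|_{L^2}=C/\eps$. From \eqref{eq:pair}, \eqref{eq:dual} with $n=1$, and interior regularity we get $\|u_\eps\|_{L^2(D_{2L})}\leqslant C/\eps$. So the two functions
\[
Z\mapsto\eps^2u_\eps(\eps Z),\qquad Z\mapsto\gamma^{-1}\eps^2u_\eps\big((0,L)+\eps Z\big)
\]
are bounded in $L^2(D_{L/(2\eps)})$. They solve elliptic equations with right-hand side $g_\star$, whose coefficients converge to those of $-\Delta$ in $C^\infty_{\mathrm{loc}}$. The only solution of $-\Delta w=g_\star$ in $L^2(\R^2)$ is $u_\star$. Hence both functions converge to $u_\star$ in $C^\infty_{\mathrm{loc}}$.

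2. On each of the two annuli $\frac12\leqslant|Z|\leqslant3$ use the conformal coordinates $t=\log|Z|$ and $\theta$. Put $\varrho=\eps^4|u_\eps|^2$, and let $v$ consist of the components of the one-form $j(u_\eps)\cdot dz/|u_\eps|^2$. By step 1, $(\varrho,v)$ converges smoothly to $(U^2,(0,2))$. By conformal invariance,
\[
\dv(\varrho v)\,dt\,d\theta=\eps^4\dv j(u_\eps)\,dz.
\]
This is supported in $1\leqslant|Z|\leqslant2$. Its integral over the first annulus vanishes by Lemma \ref{lem:flux}. The sum of the two integrals vanishes by \eqref{eq:current}, because $H_0$ is self-adjoint. So Lemma \ref{lem:glue} applies on both annuli for small $\eps$. Normalize $S$ to vanish on the outer side and set
\[
u=(1+\mu/\varrho)^{1/2}e^{iS}u_\eps.
\]
Outside the two discs $|Z|\leqslant3$ we have $u=u_\eps$, and in each hole $u$ is a constant multiple of $u_\eps$. Thus $u-u_\eps\in C^\infty_{\mathrm c}$, and $(H_0-\lambda_\eps)u$ is supported in the closed annuli, on which $u$ has no zeros. The new density and velocity are $\varrho+\mu$ and $v+\nabla S$, so $\dv j(u)=0$. By \eqref{eq:current},
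\[
V=-\frac{(H_0-\lambda_\eps)u}{u}\ \text{ on the annuli},\qquad V=0\ \text{ elsewhere}
\]
is real and smooth, and $u$ is an eigenfunction of $H_0+V$ with eigenvalue $\lambda_\eps$.

3. The function $e^{i\xi y}u(x-\xi,y)$ is an eigenfunction for the potential $V(x-\xi,y)$ with eigenvalue $\lambda_\eps+E\xi$. We choose $\xi=(\lambda-\lambda_\eps)/E$, put $x_\star=(\lambda-\lambda_\star)/E$, and take $\eps$ small.
\end{proof}

\section{Classification of flat bands}\label{sec:5}

\subsection{Polynomial structure of eigenfunctions}

The substitution $\psi=P\exp(kx-\int_0^xA)$ turns $h(k)\psi=\lambda\psi$ into
\begin{equation}\label{eq:P}
P''=2(A-k)P'+qP.
\end{equation}

\begin{lemma}\label{lem:poly}
Let \eqref{A1}, \eqref{A2} be satisfied and let $e_n\equiv\lambda$. Then \eqref{eq:P} has a solution
\[
P(x,k)=k^d+c_1(x)k^{d-1}+\dots+c_d(x)
\]
with real $c_j\in W^{2,\infty}_{\mathrm{loc}}$, such that $0\neq\psi(\cdot,k)\in L^2(\R)$ for all $k\in\C$. If \eqref{A3} holds as well, then $d=n$, and $P(x,\cdot)$ has simple real zeros $\kappa_1(x),\dots,\kappa_n(x)$ with $\kappa_l'>0$.
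\end{lemma}

\begin{proof}
1. Rationality: For real $k$ the solutions that decay at $+\infty$ and at $-\infty$ are proportional. Hence the meromorphic functions $m_+$ and $m_-$ coincide. By Section \ref{sec:3}, their common value $m$ tends to zero as $|k|\to\infty$ in all of $\C$, locally uniformly in $x$. So $m(0,k)=Q_1(k)/Q_0(k)$ with coprime real polynomials, where $Q_0$ is monic of some degree $d$.

Let $P$ solve \eqref{eq:P} with $P(0,k)=Q_0(k)$ and $P'(0,k)=Q_1(k)$. It is entire in $k$ and nontrivial for each $k$. The Wronskians of $\psi$ with the two decaying solutions vanish identically, so $\psi\in L^2(\R)$. For large $|k|$ we have $P(x,k)/Q_0(k)=\exp\int_0^xm$, which tends to $1$. By Liouville's theorem, $P(x,\cdot)$ is a monic polynomial of degree $d$.

2. Zeros: Assume \eqref{A3} and let $\Im k>0$. The function $J=\Im(\bar\psi\psi')$ tends to zero at $\pm\infty$ and satisfies
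\[
J'=-2\Im k\,(A-\Re k)|\psi|^2.
\]
Since $A$ is nondecreasing and tends to $\pm\infty$, it follows that $J>0$ on $\R$. Thus the real rational function $k\mapsto\psi'/\psi=k-A+P'/P$ maps the upper half-plane into itself. Its poles are therefore real and simple, with negative residues. As $P$ and $P'$ have no common zero, $P$ has $d$ simple real zeros $\kappa_l$. The residue at $\kappa_l$ is $-\kappa_l'$, so $\kappa_l'>0$.

3. Degree: By Sturm's oscillation theorem, each real $k$ lies in exactly $n$ of the $d$ open intervals $\kappa_l(\R)$. A finite endpoint of one of them would lie in fewer intervals than suitable nearby points. So all these intervals equal $\R$, and $d=n$.
\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof (of Theorem \ref{thm:flat})]
Both directions use monic polynomials $P_j$ of degree $j$ in $k$ which satisfy
\begin{equation}\label{eq:Pj}
P_j''=2(b_j-k)P_j'-2a_jP_j.
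\end{equation}
Under \eqref{eq:closure}, the case $j=n$ is \eqref{eq:P}.

1. Necessity: Define $a_n,b_n$ by \eqref{eq:closure} and take $P_n=P$ from Lemma \ref{lem:poly}. Suppose that for some $j\geqslant1$ we have \eqref{eq:Pj}, that $b_j$ is locally Lipschitz, that the coefficients of $P_j$ are in $W^{2,\infty}_{\mathrm{loc}}$, and that its zeros $\kappa_l$ are real and simple with $\kappa_l'>0$. We derive the same for $j-1$.

The coefficient of $k^j$ in \eqref{eq:Pj} gives $a_j=\sum_l\kappa_l'$. Hence $a_j$ is positive and locally Lipschitz. Put
\[
P_{j-1}=-P_j'/a_j,\qquad b_{j-1}=b_j-a_j'/(2a_j).
\]
Then $P_{j-1}$ is monic of degree $j-1$, and \eqref{eq:Pj} becomes
\begin{equation}\label{eq:down}
P_{j-1}'=2(b_{j-1}-k)P_{j-1}+2P_j.
\end{equation}
The coefficient of $k^{j-1}$ shows that $b_{j-1}$ is locally Lipschitz. So the coefficients of $P_{j-1}$ lie in $W^{2,\infty}_{\mathrm{loc}}$. Differentiating \eqref{eq:down} gives \eqref{eq:Pj} for $j-1$, with $a_{j-1}=a_j-b_{j-1}'$. Moreover,
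\[
\frac{P_{j-1}}{P_j}=\frac1{a_j}\sum_{l=1}^j\frac{\kappa_l'}{k-\kappa_l}
\]
has negative derivative in $k$ between its poles. Therefore $P_{j-1}$ has $j-1$ simple real zeros, and $\partial_kP_{j-1}/P_j<0$ at each of them. By \eqref{eq:down}, such a zero moves with velocity $-2P_j/\partial_kP_{j-1}>0$.

The induction ends with $P_0=1$, for which \eqref{eq:Pj} says $a_0=0$. The definitions of $b_{j-1}$ and $a_{j-1}$ are the equations \eqref{eq:toda}.

2. Sufficiency: Given a solution of \eqref{eq:toda}, \eqref{eq:closure}, define $P_{-1}=0$, $P_0=1$ and
\begin{equation}\label{eq:rec}
P_{j+1}=(k-b_j)P_j-\tfrac12a_jP_{j-1}.
\end{equation}
We claim that $P_j'=-a_jP_{j-1}$ and that \eqref{eq:Pj} holds for $0\leqslant j\leqslant n$. This is clear for $j=0$. If it holds for some $j<n$, then $P_{j+1}=(k-b_j)P_j+\frac12P_j'$, and \eqref{eq:toda} gives
\begin{align*}
P_{j+1}'&=-(b_j'+a_j)P_j=-a_{j+1}P_j,\\
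P_{j+1}''&=-2a_{j+1}(b_{j+1}-b_j)P_j-2a_{j+1}\big(P_{j+1}-(k-b_j)P_j\big)\\
&=2(b_{j+1}-k)P_{j+1}'-2a_{j+1}P_{j+1}.
\end{align*}
Since $a_1,\dots,a_{n-1}>0$, the recurrence \eqref{eq:rec} implies that the zeros of $P_n$ and $P_{n-1}$ are real, simple and interlacing. Thus $P_{n-1}/P_n$ has positive residues. From $P_n'=-a_nP_{n-1}$ we get $\kappa_l'>0$ and $\sum_l\kappa_l'=a_n$ for the zeros of $P_n$. By \eqref{A1} and \eqref{eq:closure}, these zeros grow at most quadratically in $x$. By \eqref{A2}, the function $P_n\exp(kx-\int_0^xA)$ is then an eigenfunction of $h(k)$ with eigenvalue $\lambda$ for every real $k$.

Some band function thus equals $\lambda$ on an uncountable set, and hence everywhere. Its index is $n$ by the argument in step 3 of the proof of Lemma \ref{lem:poly}.
\end{proof}

\section{Flat bands in the Iwatsuka model: The Toda chain}\label{sec:6}

Let $W=0$, $n\geqslant1$ and $\lambda>0$. Put $\bar B=\lambda/(2n+1)$ and $w_j=\log a_j$. Eliminating the $b_j$ shows that \eqref{eq:toda}, \eqref{eq:closure} are equivalent to $B=\lambda-2a_n$ together with
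\begin{equation}\label{eq:chain}
w_j''=2(a_{j+1}-2a_j+a_{j-1}),\quad j=1,\dots,n,\qquad a_0=0,\quad a_{n+1}=\lambda-a_n.
\end{equation}
In vector form this reads $w''=-2M(a-\bar a)$. Here $\bar a_j=j\bar B$, and $M$ is the positive definite tridiagonal matrix with diagonal $(2,\dots,2,3)$ and off-diagonal entries $-1$. The energy
\[
\mathcal E(w,w')=\frac14\langle w',M^{-1}w'\rangle+\sum_{j=1}^n\big(e^{w_j}-\bar a_jw_j\big)
\]
is conserved. It has compact sublevel sets, and its unique minimum is the equilibrium $a=\bar a$, $w'=0$.

\begin{proof}[Proof (of Corollary \ref{cor:iw})]
\textbf{(1)} By conservation of $\mathcal E$, all solutions of \eqref{eq:chain} are global and bounded, and those which start near the equilibrium stay near it. For these, $B=\lambda-2a_n$ is analytic and uniformly close to $\bar B$, so Theorem \ref{thm:flat} gives $e_n\equiv\lambda$. The field determines $a_n$ and $a_{n+1}$, and then $a_{n-1},\dots,a_1$ through \eqref{eq:chain}. Hence different initial data in $\R^{2n}$ give different fields, and only the equilibrium gives a constant field. For $n=1$ the other level sets of $\mathcal E$ are closed curves, so the fields are periodic.

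\textbf{(2)} Insert the polynomial from Lemma \ref{lem:poly} into \eqref{eq:P} and compare coefficients. With $c_{d+1}=0$ we obtain
\[
A'=\lambda+2c_1',\qquad c_j''=2Ac_j'+2c_1'c_j-2c_{j+1}',\quad j=1,\dots,d.
\]
This is a closed polynomial system of ordinary differential equations. Hence $A$ is real analytic.

\textbf{(3)} We have $\lambda>0$ because $h(k)>0$. For $n=0$, Theorem \ref{thm:flat} gives $B=\lambda$. For $n\geqslant1$ it gives a solution of \eqref{eq:chain}, so $B$ is bounded. Moreover, $B-\bar B=(M^{-1}w'')_n$ has a bounded primitive. If $B$ has a limit at one end, then $a_n$ is constant on the corresponding limit set of the orbit. This set is nonempty and invariant, so it is the equilibrium. The energy of the orbit is then minimal, and $B$ is constant.
\end{proof}

We close with the simplest counterexample, for which $n=1$ and $\lambda=3$. Let $w$ be the periodic solution of
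\[
w''=6(1-e^w),\qquad w(0)=\log\tfrac54,\quad w'(0)=0,
\]
and put $B=3-2e^w$. This field is nonconstant and satisfies $\frac12\leqslant B<3$. For $P=k-A+\frac12w'$ we find $P'=-e^w$ and
\[
P''=-w'e^w=2(A-k)P'+(B-3)P,
\]
which is \eqref{eq:P}. Hence
\[
\psi(x,k)=\Big(k-A(x)+\frac12w'(x)\Big)\exp\Big(kx-\int_0^xA(s)\,ds\Big)
\]
is an eigenfunction of $h(k)$ with eigenvalue $3$ for every $k\in\R$.

\end{document}
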